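\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{Remarks}{Remarks}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\om{\omega}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cP{\mathcal P}
\def\cF{\mathcal F}
\def\cC{\mathcal C}
\def\cN{\mathcal N}

\begin{document}

\title[Central binomial coefficients coprime to two primes]
{On the number of central binomial coefficients coprime to two given primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any two distinct odd primes $p$ and $q$, we prove that the number of
$n\le X$ for which $\binom{2n}{n}$ is coprime to $pq$ is $X^{\delta+o(1)}$,
where $\delta$ is the exponent predicted by Pomerance's heuristic.
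For three or more primes, whenever the predicted exponent is positive, we
obtain the predicted count with two of the primes avoided entirely and the
others contributing a factor $n^{o(1)}$. In particular, there is a sequence
of integers $n$ along which $\binom{2n}{n}$ is coprime to $15$ and has
$7$-adic valuation $o(\log n)$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Prime factors of central binomial coefficients}
The $p$-adic valuation of a quotient of factorials is a sum of values of a
periodic step function, its Landau function. For $\binom{2n}{n}$ this
function is $\lfloor 2x\rfloor-2\lfloor x\rfloor$, so that
\begin{equation}\label{eq:landau}
v_p\binom{2n}{n}=\#\big\{j\ge1:\ \{n/p^j\}\ge 1/2\big\}.
\end{equation}
Call a digit in base $p$ \emph{small} if it is less than $p/2$. By
\eqref{eq:landau}, an odd prime $p$ does not divide $\binom{2n}{n}$ if and
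only if all base $p$ digits of $n$ are small. This is Kummer's criterion.

Erd\H os, Graham, Ruzsa and Straus \cite{EGRS} proved in 1975 that, for any
two odd primes $p$ and $q$, infinitely many of the numbers $\binom{2n}{n}$
are coprime to $pq$. Graham's question, whether infinitely many are coprime
to $105=3\cdot5\cdot7$, is open.

Given distinct odd primes $p_1,\dots,p_r$, we put
$$
d_i:=\frac{\log\big((p_i+1)/2\big)}{\log p_i},\qquad
\delta:=1-\sum_{i=1}^r(1-d_i).
$$
The proportion of $n\le X$ with only small digits in base $p_i$ has order
$X^{d_i-1}$. Treating the bases as independent, as in the heuristic of
Pomerance \cite{Po} (see also \cite{BC}), gives the following prediction.

\begin{conj}\label{conj:1}
If $\delta>0$, then the number of $n\le X$ for which $\binom{2n}{n}$ is
coprime to $p_1\cdots p_r$ is $X^{\delta+o(1)}$.
\end{conj}

\subsection{Two primes}
Our first result determines the growth exponent of the set shown to be
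infinite in \cite{EGRS}. We have $d_i>1/2$, so $\delta>0$ is automatic when
$r=2$.

\begin{theo}\label{thm:1}
Conjecture~\ref{conj:1} holds for $r=2$. That is, for any two distinct odd
primes $p_1$ and $p_2$,
$$
\#\Big\{n\le X:\ \gcd\Big(\binom{2n}{n},p_1p_2\Big)=1\Big\}
=X^{d_1+d_2-1+o(1)}\qquad(X\to\infty).
$$
\end{theo}

For $p_1p_2=15$ the exponent is $0.3135\ldots$

\subsection{Three or more primes}
For $0<\ep<1/2$, let $\cN_\ep(X)$ be the number of $n\le X$ such that
$$
\gcd\Big(\binom{2n}{n},p_1p_2\Big)=1
\quad\text{and}\quad
v_{p_i}\binom{2n}{n}\le\ep\log X\ \text{ for }3\le i\le r.
$$

\begin{theo}\label{thm:2}
Let $r\ge2$, and let $p_1,\dots,p_r$ be distinct odd primes, in any order,
with $\delta>0$. There is a constant $C$, depending only on these primes,
such that for each fixed $\ep\in(0,1/2)$,
$$
X^{\delta-o(1)}\le \cN_\ep(X)\le X^{\delta+C\ep\log(1/\ep)+o(1)}
\qquad(X\to\infty).
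$$
\end{theo}

For $r=2$ the number $\cN_\ep(X)$ does not depend on $\ep$, so
Theorem~\ref{thm:2} contains Theorem~\ref{thm:1}. Every triple of distinct
odd primes has $\delta>0$, and for $3,5,7$ we have $\delta=0.0259\ldots$

\begin{coro}\label{cor:1}
Let $p_1,p_2,p_3$ be distinct odd primes. There is a sequence of integers
$n\to\infty$ along which $\binom{2n}{n}$ is coprime to $p_1p_2$ and
$v_{p_3}\binom{2n}{n}=o(\log n)$.
\end{coro}

\begin{Remarks}
(a) The new assertions are the lower bounds. The upper bounds are routine
consequences of \cite{Sh,CS}, and we include their short proof.

(b) Corollary~\ref{cor:1} does not answer Graham's question, because we do
not show that the third valuation can be zero. We also give no rate for the
terms $o(1)$.
\end{Remarks}

\subsection{Method of proof}
We choose the digits of $n$ in long blocks, starting with the leading
digits. After each block, the remaining task is described by the relative
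position of two Cantor sets and by a phase for each of the other primes.
A version of the argument in \cite{EGRS}, which is also the argument of
Newhouse's gap lemma \cite{Ne}, shows that the construction can always be
continued. Marstrand's projection theorem shows that most positions admit
the predicted number of continuations. The difficulty is that the positions
actually reached could all be exceptional.

We choose the continuations at random and build an auxiliary measure which
gives extra weight to exceptional positions. Frequent visits to these
positions would make the measure too concentrated near one point, contrary
to the theorems of Shmerkin \cite{Sh} and of Corso and Shmerkin \cite{CS}.
The extra weight can only be assigned to positions having many
continuations. Our Cantor sets have thickness exactly $1$, where the gap
lemma supplies only one. Lemma~\ref{lem:branch} supplies more, with a
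separate argument for the primes $3$ and $5$.

\subsection{Related work and perspectives}
Croot, Mousavi and Schmidt \cite{CMS} found infinitely many $n$ with at
most $\ep\log n$ large digits in each of $r$ prime bases, provided that the
primes are large in terms of $r$ and $\ep$. Bloom and Croot \cite{BC}
removed the dependence on $\ep$. For three primes their theorem applies
when all of them exceed $10^{94}$. It allows exceptional digits in every
base, and it produces $\gg_\ep\log X$ integers up to $X$.
Theorem~\ref{thm:2} covers the whole range $\delta>0$, allows no exceptional
digit in two of the bases, and gives the predicted power of $X$.

Upper bounds in this subject are forms of Furstenberg's intersection
conjecture, which was proved by Shmerkin \cite{Sh} and Wu \cite{Wu} and
extended to several bases in \cite{CS}. For versions concerning integers,
see Burrell and Yu \cite{BY} and Glasscock, Moreira and Richter \cite{GMR}.
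Yu \cite{Yu} relates Graham's question to projections of Cantor sets.
Hunt, Kan and Yorke \cite{HKY} studied how much thickness forces an
intersection to be large.

The use of Marstrand's theorem block by block along an irrational rotation
is due to Peres and Shmerkin \cite{PS}. Jordan and Rapaport \cite{JR}
applied Shmerkin's theorem to an auxiliary self-similar measure in order to
control a measure which is not self-similar, and Lemma~\ref{lem:rare} uses
this idea. For recent related work on dimensions of slices of Cantor dusts,
see \cite{Sl}.

For three primes we have no substitute for the gap lemma. This is why the
method avoids only two primes entirely.

\subsection{Structure of the paper}
Section~\ref{sec:outline} deduces Theorem~\ref{thm:2} from
Lemmas~\ref{lem:frost}--\ref{lem:rare}. Section~\ref{sec:CS} states what we
need from \cite{Sh,CS}, and Section~\ref{sec:aux} contains two Diophantine
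lemmas. Lemmas~\ref{lem:frost}--\ref{lem:rare} are proved in
Sections~\ref{sec:frost}--\ref{sec:rare}.

\section{Outline of the proof of Theorem~\ref{thm:2}}\label{sec:outline}

We may assume that $p_1<p_2$. We write $p=p_1$, $q=p_2$ and
$\delta_0=d_1+d_2-1$. Implied constants depend only on $p_1,\dots,p_r$
unless stated otherwise.

\subsection{Blocks}
Identify $\Omega=\prod_{i=2}^r[1,p_i)$ with the torus
$\prod_{i=2}^r\R_{>0}/p_i^{\Z}$, and let $T$ be multiplication by $p$ on
this torus. For $\om\in\Omega$ we put $\om_1=1$ and $\theta=\om_2$. The
induced irrational rotation of $[1,q)$ is also denoted by $T$, and sets of
$\theta$ are measured by the Haar probability measure. Let
$\om^*=T^{-1}(1,\dots,1)$. For $L\ge1$, let $\Omega_L$ be the closure of
$\{T^{kL}\om^*:k\in\Z\}$. This is a coset of a closed subgroup, and $T^L$
is uniquely ergodic on it.

Given $\om$ and $L$, we put $\la=p^{-L}$ and $\om'=T^L\om$, and we define
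integers $m_i$ by
$$
\la\om_i'=\om_ip_i^{-m_i}\qquad(1\le i\le r).
$$
Thus $m_1=L$ and $p_i^{m_i}\asymp1/\la$. An \emph{$L$-block} for $\om$ is a
vector $u=(u_1,\dots,u_r)$ with $u_i=2k_i/p_i^{m_i}$, where
$0\le k_i<p_i^{m_i}$ are integers. We call $u_i$ small if all base $p_i$
digits of $k_i$ are small, and we call $u$ small if every $u_i$ is. Put
$$
\pi_\om(u):=(u_1-\om_iu_i)_{2\le i\le r}\in\R^{r-1}.
$$
By concatenating digits, we identify a $JL$-block $u$ for $\om$ with a
sequence $u^{(0)},\dots,u^{(J-1)}$, where $u^{(j)}$ is an $L$-block for
$\om^{(j)}:=T^{jL}\om$. Then
\begin{equation}\label{eq:concat}
\pi_\om(u)=\sum_{j<J}\la^j\pi_{\om^{(j)}}(u^{(j)}).
\end{equation}

\begin{lem}\label{lem:frost}
Fix $L$. For $\om\in\Omega_L$, let $w_\om$ be a probability measure on the
$L$-blocks for $\om$. Assume that

$(i)$ the map $\om\mapsto w_\om$ is Borel, and constant near almost every
point of $\Omega_L$;

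$(ii)$ for each $S\subset\{1,\dots,r\}$ with $|S|\ge2$, every value of
$(u_i)_{i\in S}$ has $w_\om$-probability at most $\la^{|S|-1}$.

Then, for fixed $R$ and $J\to\infty$,
$$
\sum_{\pi_\om(u)\in B}\ \prod_{j<J}w_{\om^{(j)}}(u^{(j)})
\le\la^{J(r-1-o(1))},
$$
where $u$ runs over $JL$-blocks, uniformly in $\om\in\Omega_L$ and in balls
$B$ of radius $R\la^J$.
\end{lem}

Since $\sum_{i\in S}d_i\ge|S|-1+\delta$, the uniform measure on small
$L_0$-blocks satisfies the hypotheses once $L_0$ is large. Fix such an
$L_0$. There are $\asymp\la^{-\sum d_i}$ small $L$-blocks. Hence, as
$L\to\infty$ through multiples of $L_0$,
\begin{equation}\label{eq:flat}
\#\{\text{small $L$-blocks }u:\ \pi_\om(u)\in B\}\le\la^{-\delta-o(1)},
\end{equation}
uniformly in $\om\in\Omega_{L_0}$ and in balls $B$ of radius $O(\la)$.

\subsection{The upper bound}
Let $L$ be the least multiple of $L_0$ with $p^{L}>X$. Put $N=L+1$ and
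$\om=T^{-L}\om^*$, so that $\om_i=p_i^{e_i}/p^N$ for certain integers $e_i$.
If $n$ is counted by $\cN_\ep(X)$, write $n=n_i+s_i$, where $n_i$ is
obtained by replacing by $0$ each base $p_i$ digit of $n$ which is not
small. By \eqref{eq:landau}, we have $s_1=s_2=0$, and each other $s_i$ has
at most $\ep\log X$ non-zero digits. There are therefore
$X^{O(\ep\log(1/\ep))}$ possible vectors $(s_i)$.

Let $u_i/2$ be the truncation of $n_i/p_i^{e_i}$ to $m_i$ digits. The block
$u$ is small, it determines $n$ up to $O(1)$ choices, and
$u_1-\om_iu_i=2s_i/p^N+O(\la)$. The upper bound now follows from
\eqref{eq:flat}.

\subsection{Positions and their children}
A \emph{position} is a pair $(\theta,t)$ with $-\theta<t<1$. Its
\emph{overlap} $\ell(\theta,t)$ is the length of $[0,1]\cap[t,t+\theta]$.
We put $\ell(\theta,t)=0$ for other values of $t$.

Let $\cP=\cP_L(\theta)$ be the set of pairs $(a,b)=(u_1,u_2)$, taken from
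$L$-blocks, in which both entries are small. We have
$|\cP|\asymp\la^{-1-\delta_0}$. A pair selects the subintervals
$$
[a,a+\la]\subset[0,1],\qquad
t+\theta[b,b+q^{-m_2}]\subset[t,t+\theta].
$$
The map $x\mapsto(x-a)/\la$ sends them to $[0,1]$ and $[t',t'+\theta']$,
where
$$
\theta'=T^L\theta,\qquad t'=(t-z)/\la,\qquad z:=a-\theta b.
$$
We call $\ell(\theta',t')$ the overlap of the pair. If it is positive, the
pair is an \emph{$L$-child} of the position. Put
$$
\psi(\theta):=\min\{\theta-1,\,1-\theta/q\},\qquad
\kappa(\theta):=\tfrac12\inf_{s\ge0}p^s\psi(T^{-s}\theta).
$$
By the Borel--Cantelli lemma, $\kappa>0$ almost everywhere.

\begin{lem}\label{lem:gap}
For every position $(\theta,t)$ and every $L$, some pair in $\cP_L(\theta)$
has overlap at least
$$
\min\Big\{p^L\ell(\theta,t),\
\tfrac12\min_{0\le i\le L}p^{L-i}\psi(T^i\theta)\Big\}.
$$
\end{lem}

\begin{lem}\label{lem:branch}
For almost every $\theta$, the following holds. Given $\eta>0$ and $K\ge1$,
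if $L$ is large enough, then every position with $\ell(\theta,t)\ge\eta$ has
at least $K$ $L$-children of overlap at least $\kappa(T^L\theta)$.
\end{lem}

We call the intervals $[k\la,(k+1)\la)$, $k\in\Z$, \emph{slots}.

\begin{lem}\label{lem:typical}
There is $\eta_0\in(0,1/2]$ with the following property. Call a position
\emph{rich} if it has at least $\la^{-\delta_0}/L$ $L$-children of overlap
at least $\eta_0$. For almost every $\theta$, the number of slots containing
some $t\in(-\theta,1)$ for which $(\theta,t)$ is not rich is $o(1/\la)$ as
$L\to\infty$.
\end{lem}

\subsection{The remaining primes}
A \emph{cell} is a subset of $(\R/\Z)^{r-2}$ of the form
$$
Q=\prod_{i=3}^r\big[\tau_i(Q),\,\tau_i(Q)+p_i^{-m_i}\big),
\qquad \tau_i(Q)\in p_i^{-m_i}\Z\cap[0,1).
$$
Fix $0<\ep<\min\{\delta,1/7\}$, and put $M=\lceil\la^{\ep-\delta}\rceil$.
A pair $(a,b)$ is \emph{cheap} for $Q$ if, for every $i\ge3$ and every real
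$y$ with $|y-\tau_i(Q)-a/(2\om_i)|\le2p_i^{-m_i}$, we have
\begin{equation}\label{eq:cheap}
\#\big\{0\le h<m_i:\ \{p_i^hy\}\ge1/2\big\}\le\ep L.
\end{equation}
Let $\cC_Q\subset\cP$ be the set of these pairs. If $r=2$, there is a single
cell, and $\cC_Q=\cP$.

\begin{lem}\label{lem:cheap}
Let $L\to\infty$ through multiples of $L_0$. For all but a proportion $o(1)$
of the cells $Q$, a rich position $(\theta,t)$ has at least $M$ children in
$\cC_Q$ of overlap at least $\eta_0$. This holds uniformly in
$\om\in\Omega_{L_0}$ and in $t$.
\end{lem}

\subsection{A random construction}
For $\cF\subset\cP$, order the members of $\cF$ by their values of $z$,
breaking ties lexicographically. Let $\cF[k]$ consist, for each slot, of the
first $k$ and the last $k$ members with $z$ in that slot (all of them, if
there are fewer). Then $|\cF[k]|\ll k/\la$.

For a given position and $0<\eta\le1/2$, the values of $z$ giving overlap at
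least $\eta$ form a closed interval of length at least $\la$. This interval
meets each slot in an initial or a final segment. Consequently,
\begin{equation}\label{eq:select}
\begin{gathered}
\text{a position with at least $k$ children in $\cF$ of overlap $\ge\eta$}\\
\text{has at least $k$ such children in $\cF[k]$.}
\end{gathered}
\end{equation}

Choose $0<\eta\le\eta_0/2$ such that $\{\kappa<\eta\}$ has measure less than
$\ep$. Next choose a large integer $K$, and then a large multiple $L$ of
$L_0$. Let $\Gamma$ be the set of $\theta$ with these two properties:
\begin{enumerate}
\item[(A)] every position $(\theta,t)$ of overlap at least $\eta$ has at
least $K$ children of overlap at least $\eta$;
\item[(B)] at most $1/(K\la)$ slots contain some $t\in(-\theta,1)$ for which
$(\theta,t)$ is not rich.
\end{enumerate}
The set $\Gamma$ is semialgebraic, hence a finite union of intervals and
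points. By Lemmas~\ref{lem:branch} and~\ref{lem:typical}, its complement has
measure less than $2\ep$ when $L$ is large.

A \emph{state} is a triple $(\om,t,\tau)$, where $(\theta,t)$ is a position
and $\tau\in(\R/\Z)^{r-2}$. Let $Q$ be the cell containing $\tau$. We
distinguish three types of state, depending only on $(\om,t,Q)$, and choose
a child accordingly.

\smallskip
\emph{Type I.} There are at least $M$ children in $\cC_Q$ of overlap at
least $\eta$. We choose uniformly among those which lie in $\cC_Q[M]$.

\emph{Type II.} The state is not of type I, but $\theta\in\Gamma$ and
$\ell(\theta,t)\ge\eta$. We choose uniformly among the children in $\cP[K]$
of overlap at least $\eta$.

\emph{Type III.} In all other cases, we choose the first pair in $\cP[1]$
which maximises $\min\{\ell(\theta',t'),1/2\}$.
\smallskip

By \eqref{eq:select}, there are at least $M$ choices in type I and at least
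$K$ in type II, and the maximum in type III equals the maximum over all of
$\cP$. If $(a,b)$ is chosen, the next state is $(\om',t',\tau')$, where
$$
\tau_i'=p_i^{m_i}\big(\tau_i+a/(2\om_i)\big)\bmod1.
$$

Let $J$ be the largest integer for which $N:=JL+1$ satisfies $p^N\le X$. We
perform $J$ steps, starting from
$$
\om^{(0)}=T^{-JL}\om^*=(p_i^{e_i}/p^N)_i,\qquad t=0,\qquad\tau=0.
$$
Put $\theta_i=T^i\om_2^{(0)}$, and let $\ell_j$ be the overlap after $j$
steps. We have $\ell_0=1$. Lemma~\ref{lem:gap} gives, by induction on $j$,
\begin{equation}\label{eq:overlap}
\ell_j\ge\min\Big\{\eta,\ \tfrac12\min_{0\le i\le jL}p^{jL-i}\psi(\theta_i)\Big\}.
\end{equation}
This is positive for $j\le J$, because $\theta_i\ne1$ for $i<N$. Thus all
$J$ steps can be carried out.

\begin{lem}\label{lem:rare}
If $K$, $L$ and $J$ are sufficiently large, chosen in this order, then with
probability at least $1/2$ at most $\ep J$ of the steps are of type II.
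\end{lem}

\subsection{The lower bound}
We first count the steps of type III. By uniform equidistribution for the
rotation $T^L$, at most $3\ep J$ indices $j<J$ have
$\theta_{jL}\notin\Gamma$, provided that $J$ is large.

If $\ell_j<\eta$, then \eqref{eq:overlap} gives an $s\in[0,jL]$ with
$p^s\psi(\theta_{jL-s})<2\eta$. Let $D$ be a constant. If $s<D$, then
$\theta_{jL}$ lies in a fixed finite union of intervals contained in
$\{\kappa<\eta\}$. For large $J$, this accounts for at most $2\ep J$
indices. By Lemma~\ref{lem:baker} below, the indices with $s\ge D$ number
$\ll N\sum_{s\ge D}p^{-s/B_0}$, which is at most $\ep J$ if $D$ is large in
terms of $L$ and $\ep$. Hence every path has at most $6\ep J$ steps of
type III.

By Lemma~\ref{lem:rare}, the paths with at least $(1-7\ep)J$ steps of type I
have total probability at least $1/2$. Each of them has probability at most
$M^{-(1-7\ep)J}$. Their number is therefore at least
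\begin{equation}\label{eq:paths}
\tfrac12M^{(1-7\ep)J}\gg_L X^{(\delta-\ep)(1-7\ep)}.
\end{equation}

Consider one of these paths. In the initial coordinates, it ends with two
overlapping intervals. After multiplication by $p^N$ they become
$[2kp,2kp+p]$ and $[2k'q,2k'q+q]$, where $k$ and $k'$ have only small digits
in bases $p$ and $q$, respectively. The left endpoint of their intersection
is an even integer $2n$. We have $0\le n-kp<p/2$ and $0\le n-k'q<q/2$, so
$\binom{2n}{n}$ is coprime to $pq$. Moreover $n\le X$, and different paths
give different integers $n$.

Let $x^{(j)}$ be the point $2n/p^N$ in the coordinates reached after $j$
steps. For $i\ge3$, put
\begin{equation}\label{eq:phase}
y_i^{(j)}:=\tau_i^{(j)}+x^{(j)}/(2\om_i^{(j)}).
\end{equation}
Then $y_i^{(0)}=n/p_i^{e_i}<1/2$ and
$y_i^{(j+1)}\equiv p_i^{m_i}y_i^{(j)}\pmod1$, where $m_i$ refers to step
$j$. By \eqref{eq:landau}, $v_{p_i}\binom{2n}{n}$ is, up to $O(1)$, the sum
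over $j<J$ of the left-hand side of \eqref{eq:cheap} at $y=y_i^{(j)}$. If
$(a,b)$ is chosen at step $j$, then $x^{(j)}\in[a,a+\la]$, and
$\la/\om_i\le p_i^{-m_i}$. Thus \eqref{eq:cheap} applies at every step of
type I, while any other step contributes $O(L)$. It follows that
$v_{p_i}\binom{2n}{n}\ll\ep\log X$.

Since $\ep$ may be taken arbitrarily small and $\cN_\ep(X)$ increases with
$\ep$, the lower bound in Theorem~\ref{thm:2} follows from
\eqref{eq:paths}.

\section{Dynamically driven self-similar measures}\label{sec:CS}

Let $U$ be a continuous, uniquely ergodic map of a compact metric space $Y$,
with invariant measure $\mathbf P$, and let $0<\la<1$. For $y\in Y$, let
$\Delta(y)$ be a probability measure on $\R^d$ consisting of a bounded
number of atoms in a fixed bounded set. Assume that $\Delta$ is Borel and
weakly continuous $\mathbf P$-almost everywhere. These data form a
\emph{model}.

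Let $\mu_y$ be the law of $\sum_{j\ge0}\la^jZ_j$, where the $Z_j$ are
independent with laws $\Delta(U^jy)$. For $s>1$, put
$$
D_k(y,s):=-\frac{1}{k(s-1)}\log_2\sum_I\mu_y(I)^s,\qquad
D(s):=\liminf_{k\to\infty}\int D_k(y,s)\,d\mathbf P(y),
$$
where $I$ runs over dyadic cubes of side $2^{-k}$. The number $D(s)$ is the
$L^s$-dimension of the model. It is at most $d$, and it is unchanged by an
invertible linear change of coordinates.

The model is \emph{exponentially separated} if, for almost every $y$, there
is $A$ such that, for infinitely many $J$, different sequences of atoms
$z_j$ of $\Delta(U^jy)$ give sums $\sum_{j<J}\la^jz_j$ at distance at least
$\la^{AJ}$. It is \emph{$s$-unsaturated} if its orthogonal projection to
every hyperplane has $L^s$-dimension greater than $D(s)-1$. For $d=1$ this
means that $D(s)<1$.

\begin{prop}[Shmerkin; Corso and Shmerkin]\label{prop:CS}
Let $s>1$.

$(i)$ For every model, $\liminf_{k\to\infty}\inf_{y\in Y}D_k(y,s)\ge D(s)$.

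$(ii)$ If the model is exponentially separated and $s$-unsaturated, then
$$
D(s)=\frac{1}{(s-1)\log\la}\int\log\sum_z\Delta(y)(\{z\})^s\,d\mathbf P(y).
$$
\end{prop}

Part $(ii)$ is the main theorem of \cite[Sec.~1.4]{CS}. Part $(i)$ is the
uniform lower bound proved in the same paper and summarised in
\cite[Sec.~1.7]{CS}. Theorem~\ref{thm:1} uses only the case $d=1$, which is
due to Shmerkin \cite[Theorem~1.11]{Sh}.

\section{Auxiliary lemmas}\label{sec:aux}

We write $\|x\|$ for the distance from $x$ to $\Z$. By Baker's theorem
\cite[Theorem~3.1]{Ba}, there is a constant $B_0$ such that
\begin{equation}\label{eq:baker}
\|m\log p/\log q\|\gg m^{-B_0}\qquad(m\ge1).
\end{equation}
In particular, $|p^i-q^j|\to\infty$ as $i+j\to\infty$.

\begin{lem}\label{lem:baker}
Let $\theta_i=T^{i-N}1$ and $\rho>0$. The number of $0\le i<N$ with
$\psi(\theta_i)<\rho$ is $\ll N\rho^{1/B_0}$.
\end{lem}

\begin{proof}
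For such an $i$, the integer $m=N-i$ satisfies
$\|m\log p/\log q\|\ll\rho$. So does $m=0$. By \eqref{eq:baker}, any two of
these integers differ by $\gg\rho^{-1/B_0}$.
\end{proof}

The next lemma allows us to work on $\Omega_L$ without knowing its
dimension.

\begin{lem}\label{lem:sublevel}
Let $c_1,\dots,c_r$ be real numbers with $\max|c_i|=1$. For $0<\rho<1$, the
set of $\om\in\Omega_L$ with $|\sum_{i=1}^rc_i\om_i|<\rho$ has measure
$\ll_L\rho^{1/r}$.
\end{lem}

\begin{proof}
Let $H$ be the closed subgroup of which $\Omega_L$ is a coset. We use the
coordinates $\log\om_i$ and denote the corresponding coordinates on the Lie
algebra of $H$ by $\xi_2,\dots,\xi_r$. Since $\log p/\log p_i$ is
irrational, $H$ maps onto each coordinate circle. Thus no $\xi_i$ vanishes
identically. If $\xi_i=\xi_j$ identically for some $i\ne j$, the diagonal
would be the Lie algebra of a closed subgroup of the $(i,j)$ coordinate
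torus. This is impossible, because $\log p_i/\log p_j$ is irrational. We may
therefore fix a vector in the Lie algebra for which
$\xi_1:=0,\xi_2,\dots,\xi_r$ are distinct.

The flow in this direction preserves the measure on $\Omega_L$. Along an
orbit, for times $x\in[0,1]$, the sum $\sum c_i\om_i$ is given piecewise by
a bounded number of functions $F(x)=\sum c_i'e^{\xi_ix}$ with
$\max|c_i'|\asymp1$. The Vandermonde determinant gives
$\max_{0\le k<r}|F^{(k)}(x)|\gg1$, and the derivatives of order at most $r$
are bounded. Hence $[0,1]$ splits into a bounded number of intervals, on
each of which $|F^{(k)}|\gg1$ for a fixed $k<r$. By the standard sublevel
set estimate, $|F|<\rho$ only on a set of length $\ll\rho^{1/r}$. Fubini's
theorem completes the proof.
\end{proof}

\section{Proof of Lemma~\ref{lem:frost}}\label{sec:frost}

For a surjective linear map $\phi:\R^{r-1}\to\R^d$, consider the model on
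$(\Omega_L,T^L)$ in which $\Delta(\om)$ is the image of $w_\om$ under
$\phi\circ\pi_\om$. We claim that $D(s)=d$ for all $s>1$.

We can write $\phi\pi_\om(u)=\sum_{i=1}^r\om_iu_iv_i$, where the fixed
vectors $v_i$ span $\R^d$ and have sum $0$. For $d\ge1$, the set
$S=\{i:v_i\ne0\}$ therefore has at least $d+1$ elements.

Suppose that two $JL$-blocks differ in a coordinate belonging to $S$. Then
some coordinate of the difference of their images is a linear form in
$\om_1,\dots,\om_r$ with a coefficient of size $\gg_\phi\la^J$. As $\om$ and
the blocks vary, at most $\la^{-O(J)}$ such forms occur. By
Lemma~\ref{lem:sublevel} and the Borel--Cantelli lemma, there is $A$ such
that, for almost every $\om$, none of these forms vanishes, and for large
$J$ all of them have absolute value at least $\la^{AJ}$. Hence the model is
exponentially separated.

It also follows that, for almost every $\om$, distinct values of
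$(u_i)_{i\in S}$ give distinct atoms of $\Delta(\om)$. By hypothesis $(ii)$,
each atom has mass at most $\la^{|S|-1}\le\la^d$. The right-hand side of the
formula in Proposition~\ref{prop:CS}$(ii)$ is thus at least $d$.

We now prove the claim by induction on $d$, the case $d=0$ being trivial.
By the induction hypothesis, every projection of the model to a hyperplane
has $L^s$-dimension $d-1$. If $D(s)<d$, then the model is $s$-unsaturated,
and Proposition~\ref{prop:CS}$(ii)$ gives $D(s)\ge d$. This contradiction
proves the claim.

Finally, let $\phi$ be the identity. By Proposition~\ref{prop:CS}$(i)$,
every ball of radius $O(\la^J)$ has $\mu_\om$-measure at most
$\la^{J(1-1/s)(r-1-o(1))}$, uniformly in $\om$. By \eqref{eq:concat}, the
sum in the lemma is at most the $\mu_\om$-measure of an
$O(\la^J)$-neighbourhood of $B$. Since $s$ is arbitrary, the lemma follows.
\qed

\section{Proof of Lemma~\ref{lem:gap}}\label{sec:gap}

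We may assume that $\psi(T^i\theta)>0$ for $0\le i\le L$. Call the numbers
$p^{-i}$ the \emph{$p$-levels} and the numbers $\theta q^{-j}$ the
\emph{$q$-levels}. We choose one digit at a time, passing through the levels
in $[\la,1)$ in decreasing order.

At a $g$-level $\sigma$, where $g\in\{p,q\}$, we have an interval $I$ of
length $g\sigma$ and an interval $I'$ belonging to the other prime. Divide
$I$ into $g$ equal parts and keep every other part, including the two
extreme ones. We call the kept parts \emph{pieces}. The interval $I$ is to
be replaced by one of them.

Let $\ell=|I\cap I'|>0$, and let $\sigma^+=\min\{|I|,|I'|\}$ be the
preceding level. If neither interval contains the other, then $I\cap I'$
contains an endpoint of $I$. The piece at that end meets $I'$ in length
$\min\{\ell,\sigma\}$. Otherwise $\ell=\sigma^+$, and $I\cap I'$ either
contains a whole piece or meets at most one gap and two pieces. In all
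cases, some piece meets $I'$ in length at least
\begin{equation}\label{eq:onelevel}
\min\{\ell,\ \sigma,\ (\sigma^+-\sigma)/2\}.
\end{equation}

Since $p<q$, at most one $q$-level lies between $p^{-i}$ and $p^{-i-1}$. If
there is one, its distances to these two levels are
$p^{-i}(1-T^i\theta/q)$ and $p^{-i-1}(T^{i+1}\theta-1)$. If there is none,
then $(\sigma^+-\sigma)/2\ge\sigma$ at the level $\sigma=p^{-i-1}$. As
$\psi<1$, iteration of \eqref{eq:onelevel} leaves an intersection of length
at least
$\min\{\ell(\theta,t),\frac12\min_{i\le L}p^{-i}\psi(T^i\theta)\}$.
Multiplication by $p^L$ gives the lemma.
\qed

\section{Proof of Lemma~\ref{lem:branch}}\label{sec:branch}

We take $\theta$ irrational, so that all levels are distinct. By
\eqref{eq:onelevel}, an intersection of positive length can then always be
continued. It suffices to prove the following assertion:
\begin{equation}\label{eq:two}
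\begin{gathered}
\text{for almost every $\theta$, each position $(\theta,t)$ has}\\
\text{at least two $L$-children for some $L$.}
\end{gathered}
\end{equation}
Indeed, for almost every $\theta$ this property then holds at every
$T^i\theta$. By iteration, each $t$ has at least $K$ $L_t$-children for some
$L_t$. Their overlaps remain bounded away from $0$ in a neighbourhood of
$t$. Finitely many of these neighbourhoods cover the compact set
$\{t:\ell(\theta,t)\ge\eta\}$. Applying Lemma~\ref{lem:gap} to each of the
$K$ children, we obtain $K$ $L$-children of overlap at least
$\kappa(T^L\theta)$ for all large $L$.

Suppose then that, starting from some position, exactly one piece meets
$I'$ in positive length at every level. We derive a contradiction for
$\theta$ outside a null set which does not depend on $t$.

\subsection{First step: the depth}
Define the \emph{depth} of two overlapping intervals by
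$$
w:=\min\{\max I-\min I',\ \max I'-\min I\}>0.
$$
Consider a $g$-level $\sigma$. Put $\sigma'=|I'|$, so that
$\sigma'>\sigma$, and let $w'$ be the depth after $I$ has been replaced. We
claim that one of the following holds:
\begin{align}
&w\le2\sigma,\qquad w'=\min\{w,\ \sigma+\sigma'-w\};\tag{E}\\
&g\ge5,\qquad\sigma'\le3\sigma,\qquad w\ge\sigma+\sigma',\qquad
\sigma'-\sigma\le w'\le w-2\sigma.\tag{M}
\end{align}

By reflection, assume that $w=\max I-\min I'$. Number the pieces from the
right by $k=0,\dots,(g-1)/2$. The $k$-th piece overlaps $I'$ if and only if
$0<w-2k\sigma<\sigma+\sigma'$, and the resulting depth is the distance from
$w-2k\sigma$ to $\{0,\sigma+\sigma'\}$. If the unique admissible index is
$0$, the failure of the index $1$ gives (E).

If the unique admissible index is $k>0$, the failure of $k-1$ gives
$w-2k\sigma\ge\sigma'-\sigma$. Since $w\le(g\sigma+\sigma')/2$, this
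excludes $k=(g-1)/2$. Thus $g\ge5$, and the failure of $k+1$ gives
$w-2k\sigma\le2\sigma$. These inequalities give (M).

In both cases,
\begin{equation}\label{eq:depth}
w'\ge\min\{w,\ \sigma'-\sigma\},\qquad\text{and $w'=w$ if $w\le\sigma$.}
\end{equation}

\subsection{Second step: the case $(p,q)\ne(3,5)$}
If $p\ge5$, let $(g,h)=(q,p)$ and $V=(3,5)$. If $p=3$ and $q\ge7$, let
$(g,h)=(3,q)$ and $V=(5,7)$. Let $V'$ be the set of $\rho\in V$ such that
$$
|g^i-\rho h^j|>2\qquad\text{for all }i\ge1,\ j\ge0.
$$
The conditions with $j=0$ hold throughout $V$. For each $j\ge1$, at most one
$i$ excludes any point of $V$, and it excludes a set of length at most
$4h^{-j}$. Since $h\ge5$, the set $V'$ has Lebesgue measure at least $1$.

Along the $g$-levels, the ratio $\sigma'/\sigma$ follows an irrational
rotation of $\R_{>0}/h^{\Z}$. For almost every $\theta$, it therefore lies
in $V'$ at arbitrarily small $g$-levels $\sigma$. Take such a level with
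$2\sigma$ less than the initial depth. By \eqref{eq:depth}, we arrive there
with $w>2\sigma$. We also have $\sigma'>3\sigma$. This excludes both (E)
and (M).

\subsection{Third step: a pattern of levels for $(p,q)=(3,5)$}
Rescale so that a given $3$-level equals $1$, and suppose that $1-\alpha$ is
a $5$-level. We show that the following three properties hold on a set of
$\alpha\in(0,10^{-3})$ of positive measure:
\begin{enumerate}
\item[(a)] $|3^i-5^j(1-\alpha)|\ge2-5\alpha$ for all $i,j\ge1$;
\item[(b)] there are a $3$-level $s$ and a $5$-level $(1+\beta)s$ with
$2.5s<\alpha<3s$ and $0<\beta<10^{-3}$;
\item[(c)] there are a $3$-level $s'$ and a $5$-level $vs'$ with
$2.5s'<\beta s<2.9s'$ and $0.99<v<1$.
\end{enumerate}

Choose large $i_2,j_2$ with $0.995<3^{i_2}/5^{j_2}<0.996$, and let
$V=(2.5\cdot3^{-i_2},\,2.9\cdot3^{-i_2})$. There are arbitrarily large
$i_1,j_1$ for which $3^{i_1}/5^{j_1}-1$ lies in the middle third of $V$. Put
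$s=3^{-i_1}$ and $s'=3^{-i_2}s$. If $i_1$ is large, then for every
$\alpha\in(2.5s,3s)$ the number $\beta=(1-\alpha)3^{i_1}/5^{j_1}-1$ lies in
$V$. Thus (b) and (c) hold, with $v=(1+\beta)3^{i_2}/5^{j_2}$.

For (a), we first note that $5^j-3^i=2$ forces $i=j=1$. Indeed, if $i\ge2$,
reduction modulo $9$ gives $j\equiv5\pmod6$. Reduction modulo $7$ then gives
$6\mid i$, which is impossible modulo $4$.

The inequality in (a) holds for $i=j=1$, and whenever $5^j<3^i$. A failure
therefore requires
$$
E:=5^j-3^i\ge4\qquad\text{and}\qquad|5^j\alpha-E|<2.
$$
For $\alpha<3s$, this implies $5^js>(E-2)/3\ge2/3$. As $s\to0$, the least
possible $j$ tends to infinity. By \eqref{eq:baker}, so does $E$, and hence
so does $5^js$. For each such $j$ there is at most one possible $i$, and it
excludes an interval of length $4\cdot5^{-j}$. The excluded subset of
$(2.5s,3s)$ thus has measure $o(s)$. This proves our assertion.

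\subsection{Fourth step: the contradiction for $(p,q)=(3,5)$}
By ergodicity, for almost every $\theta$ the pattern (a)--(c) occurs at
arbitrarily small $3$-levels. Take one at which the initial depth, after
rescaling, exceeds $2$. Recall that only (E) is possible at a $3$-level.

By (a) and \eqref{eq:depth}, we reach the level $1$ with $w\ge2-5\alpha$.
At this level (E) gives $w\le2$ and leaves $w$ unchanged. At the next level,
$\sigma=1-\alpha$ and $\sigma'=1$. Here (E) gives $w'\in[\alpha,4\alpha]$,
while (M) gives $w'\in[\alpha,2\alpha]$.

Now measure lengths in units of $s$, so that $2.5\le w\le12$. The levels
above $12$ do not change $w$. The next levels are
$$
9,\qquad5(1+\beta),\qquad3,\qquad1+\beta,\qquad1.
$$
By \eqref{eq:depth}, after the first three we have $w\ge2+5\beta$. Thus (E)
fails at the level $1+\beta$, and (M) leaves a depth of at least $2-\beta$.
At the level $1$, (E) then gives $w'\in[\beta,2\beta]$.

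Finally measure lengths in units of $s'$, so that $2.5\le w\le5.8$. The
levels from $9$ upwards do not change $w$. The next levels are $5v$, $3$ and
$1$. At the level $5v$, (M) is impossible and (E) leaves $w$ unchanged. At
the level $3$, we obtain $w'=\min\{w,3+5v-w\}\ge2.15$. This contradicts (E)
at the level $1$, and \eqref{eq:two} is proved.
\qed

\section{Proof of Lemma~\ref{lem:typical}}\label{sec:typical}

Let $x,y\in[0,1]$ be independent random numbers whose digits, in bases $p$
and $q$ respectively, are independent and uniformly distributed among the
even digits. Let $\nu_\theta$ be the law of $x-\theta y$. It is supported on
$[-\theta,1]$. Conditioning on the leading digits, we obtain
\begin{equation}\label{eq:selfsim}
\nu_\theta(I)=\frac1{|\cP|}\sum_{(a,b)\in\cP}
\nu_{\theta'}\Big(\frac{I-z}{\la}\Big),\qquad z=a-\theta b.
\end{equation}
The law of $(x,y)$ gives mass $\ll\rho^{1+\delta_0}$ to each ball of radius
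$\rho$, so it has finite $1$-energy. Almost every projection of a planar
measure of finite $1$-energy is absolutely continuous
\cite[Theorem~9.7]{Ma}. Thus $\nu_\theta$ has a density $f_\theta$ for
almost every $\theta$.

We first show that $f_\theta>0$ almost everywhere on $(-\theta,1)$. Let
$h(\theta)>0$ be the Lebesgue measure of $\{f_\theta>0\}$. By Poincar\'e
recurrence, $\limsup_Lh(T^L\theta)>0$ for almost every $\theta$. For
irrational $\theta$, Lemma~\ref{lem:gap} shows that every position
$(\theta,t)$ has an $L$-child. By \eqref{eq:selfsim}, the
$(q+1)\la$-neighbourhood of $t$ then meets $\{f_\theta>0\}$ in measure at
least $\la h(T^L\theta)$. Hence $\{f_\theta=0\}$ has no density point in
$(-\theta,1)$, as required.

Let $t_0$ be a Lebesgue point of $f_\theta$ with $f:=f_\theta(t_0)>0$, and
fix $0<\gamma\le1/2$. For $|t-t_0|\le\la$, put
$I=[t-\gamma\la,t+\gamma\la]$. Uniformly in $t$, we have
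$\nu_\theta(I)=(2\gamma f+o(1))\la$. Each measure in the decomposition
\eqref{eq:selfsim} which gives mass to $I$ is supported within $(q+3)\la$ of
$t_0$. For large $L$, there are therefore $\ll f\la|\cP|$ of them.

Suppose that a pair has overlap less than $\gamma$. Then $(I-z)/\la$ meets
$[-\theta',1]$ only within $2\gamma$ of an endpoint. This confines both $x$
and $y$ to intervals of length $2\gamma$, so the corresponding term of the
sum in \eqref{eq:selfsim} is $\ll\gamma^{1+\delta_0}$. Together these pairs
contribute $\ll\gamma^{1+\delta_0}f\la$ to $\nu_\theta(I)$. We choose
$\gamma=\eta_0$, depending only on $p$ and $q$, so that this contribution is
at most $\gamma f\la/2$.

For large $L$, the position $(\theta,t)$ thus has at least
$\eta_0f\la|\cP|\ge\la^{-\delta_0}/L$ children of overlap at least $\eta_0$.
We have shown that, for almost every $t_0\in(-\theta,1)$ and all $L$ large
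in terms of $t_0$, every position within $\la$ of $t_0$ is rich. The set of
$t_0$ for which this fails at a given $L$ has measure $o(1)$. It contains
all the slots counted in the lemma, except possibly two at the ends.
\qed

\section{Proof of Lemma~\ref{lem:cheap}}\label{sec:cheap}

If $r=2$, then $\delta=\delta_0$ and the lemma is immediate. Let $r\ge3$.

\subsection{First step: a set of suitable cells}
Fix an integer $k$ such that $2^{2-k}m_i\le\ep L/4$ for all $i$ and all
large $L$. Consider $y\in\R/\Z$ whose first $m_i$ digits in base $p_i$ are
small. Call an index $0\le h\le m_i-k$ \emph{exposed} if the digits in
places $h+1,\dots,h+k$ are all $0$ or all $(p_i-1)/2$. If $h$ is not
exposed, then
\begin{equation}\label{eq:margin}
p_i^{-k}\le\{p_i^hy\}\le\tfrac12-\tfrac12p_i^{-k}.
\end{equation}
Let $G_i$ be the set of these $y$ which have at most $2^{2-k}m_i$ exposed
indices. A given index is exposed with conditional probability at most
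$2^{1-k}$. By Markov's inequality, $G_i$ has measure $\gg\la^{1-d_i}$. It is
a union of base $p_i$ intervals of length $p_i^{-m_i}$.

Let $G(Q)$ be the number of children $(a,b)$ of overlap at least $\eta_0$
such that
$$
\tau_i(Q)+a/(2\om_i)\in G_i\qquad(3\le i\le r).
$$
Since the position is rich, the average of $G(Q)$ over all cells is
$$
\gg\frac{\la^{-\delta_0}}L\prod_{i\ge3}\la^{1-d_i}=\frac{\la^{-\delta}}L.
$$
Given a child counted by $G(Q)$, let $u_i/2$ be the truncation of
$\{\tau_i(Q)+a/(2\om_i)\}$ to $m_i$ digits. The block
$u=(a,b,u_3,\dots,u_r)$ is small. Its image $\pi_\om(u)$ lies in one of
$2^{r-2}$ balls of radius $O(\la)$ determined by $\om$, $t$ and $Q$. Thus
\eqref{eq:flat} gives $G(Q)\le\la^{-\delta-o(1)}$. It follows that the set
$\mathcal Q$ of cells with $G(Q)\ge M$ contains a proportion at least
$e^{-o(L)}$ of all cells.

\subsection{Second step: changing a few digits}
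A random cell is a string of $m=m_3+\dots+m_r\asymp L$ independent digits.
Let $F(Q)$ be its Hamming distance to $\mathcal Q$. The bounded differences
inequality \cite{Mc} gives
$$
e^{-o(L)}\le\Pr(F=0)\le\exp\big(-2(\mathbb EF)^2/m\big).
$$
Hence $\mathbb EF=o(L)$. By Markov's inequality, all but a proportion $o(1)$
of the cells $Q$ differ from some $Q_0\in\mathcal Q$ in at most
$\ep L/(4k+8)$ digits.

We check that every child counted by $G(Q_0)$ is cheap for $Q$. Let $y$ be
as in \eqref{eq:cheap}, and put $y_0=\tau_i(Q_0)+a/(2\om_i)\in G_i$. Suppose
that $h\le m_i-k-3$ is not exposed for $y_0$, and that $\tau_i(Q)$ and
$\tau_i(Q_0)$ have the same digits in places $h+1,\dots,h+k+2$. Then
$$
\|p_i^h(y-y_0)\|\le p_i^{-k-2}+2p_i^{-k-3}<\tfrac12p_i^{-k},
$$
and \eqref{eq:margin} gives $\{p_i^hy\}<1/2$. The remaining indices $h$
number at most $\ep L/4+\ep L/4+k+3$, which is at most $\ep L$ for large
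$L$. All the estimates are uniform in $\om$ and $t$.
\qed

\section{Proof of Lemma~\ref{lem:rare}}\label{sec:rare}

\subsection{First step: weights on pairs}
Let $\om\in\Omega_L$, and let $Q$ be a cell. Let $\mathcal B_Q$ be the set
of pairs in $\cP[K]$ which are children of some $(\theta,t)$ with
$(\om,t,Q)$ of type II. Define a function on $\cP$ by
$$
W_Q:=\frac{\la}{M}\mathbf 1_{\cC_Q[M]}
+\la\mathbf 1_{\mathcal B_Q}+\la\mathbf 1_{\cP[1]}.
$$
Suppose that a state with cell $Q$ chooses $(a,b)$ with probability $P>0$.
Then
\begin{equation}\label{eq:dominate}
W_Q(a,b)\ge
\begin{cases}
\la KP&\text{in type II},\\
\la P&\text{in types I and III},
\end{cases}
\end{equation}
because $P\le1/M$ in type I and $P\le1/K$ in type II.

We have $W_Q\le3\la$. We claim that, for large $L$,
\begin{equation}\label{eq:mass}
\mathbb E_Q\sum_{(a,b)\in\cP}W_Q(a,b)\ll1,
\end{equation}
where $\mathbb E_Q$ denotes the average over cells. The implied constant
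does not depend on $\ep$, $\eta$, $K$ or $L$.

The first and third terms of $W_Q$ have total mass $O(1)$, since
$|\cF[k]|\ll k/\la$. The second term vanishes unless $\theta\in\Gamma$. In
that case, consider a slot in which all positions are rich. Choose an
$\eta\la$-dense set of $O(1/\eta)$ of these positions, and apply
Lemma~\ref{lem:cheap} to each. Moving $t$ by at most $\eta\la$ changes the
overlap of a pair by at most $\eta\le\eta_0/2$. For large $L$, it follows
that all $t$ in this slot give type I, except for a proportion at most $1/K$
of the cells $Q$.

Together with (B), this shows that the average number of slots containing a
$t$ of type II is $\ll1/(K\la)$. A child of $(\theta,t)$ has
$|z-t|\le q\la$, and $\cP[K]$ has at most $2K$ members in each slot. Thus
$\mathbb E_Q|\mathcal B_Q|\ll1/\la$, which proves \eqref{eq:mass}.

\subsection{Second step: weights on blocks}
Extend $W_Q$ by zero outside $\cP$. Say that a cell $Q$ is \emph{adjacent}
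to an $L$-block $u$ if
$$
\|\tau_i(Q)+u_1/(2\om_i)-u_i/2\|\le2p_i^{-m_i}\qquad(3\le i\le r).
$$
Each block has $O(1)$ adjacent cells. Given $Q$ and $(u_1,u_2)$, there are
$O(1)$ adjacent blocks. Put
$$
\widetilde w_\om(u):=c\la^{r-2}\sum_{Q\text{ adjacent to }u}W_Q(u_1,u_2).
$$
There are $\asymp\la^{2-r}$ cells, so \eqref{eq:mass} shows that
$\widetilde w_\om$ has total mass $O(c)$. Moreover
$\widetilde w_\om(u)\ll c\la^{r-1}$, and each coordinate of $u$ takes
$O(1/\la)$ values. We may therefore fix $c>0$, depending only on the primes,
so that the total mass is at most $1$ and every value of $(u_i)_{i\in S}$
has mass at most $\frac12\la^{|S|-1}$.

Spread the missing mass uniformly over all $L$-blocks, and call the
resulting probability measure $w_\om$. This adds $O(\la^{|S|})$ to the mass
of a value of $(u_i)_{i\in S}$. Hence hypothesis $(ii)$ of
Lemma~\ref{lem:frost} holds for large $L$.

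For fixed $L$, there are finitely many relevant blocks, cells and slots.
All the sets used to define $w_\om$ are described by finitely many
polynomial inequalities, with quantifiers over the real variables $t$ and
$y$. By the Tarski--Seidenberg theorem, $w_\om$ depends only on the signs of
finitely many polynomials in $\om_2,\dots,\om_r$. Outside the null set where
one of these coordinates equals $1$, the polynomials are real analytic
functions on the manifold $\Omega_L$. Their signs are therefore constant
near almost every point. This gives hypothesis $(i)$.

\subsection{Third step: an exponential moment}
To each path of the random construction we associate a $JL$-block $u$. At
step $j$, the first two coordinates of $u^{(j)}$ are the chosen pair. For
$i\ge3$, we let $u_i^{(j)}/2$ be the truncation to $m_i$ digits of
$\{y_i^{(j)}\}$, with $y_i^{(j)}$ as in \eqref{eq:phase}. That definition
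makes sense for every path.

Different paths give different blocks, and the cell of the state at step $j$
is adjacent to $u^{(j)}$. Each of the numbers $\om_i^{(0)}u_i$,
$1\le i\le r$, is within $O(\la^J)$ of $2n/p^N$. Consequently
$\pi_{\om^{(0)}}(u)$ lies in a ball of radius $O(\la^J)$ about the origin.

Let $Z$ be the number of steps of type II. By \eqref{eq:dominate},
$$
\prod_{j<J}w_{\om^{(j)}}(u^{(j)})\ge(c\la^{r-1})^JK^Z\Pr(\text{path}).
$$
We sum over all paths and apply Lemma~\ref{lem:frost}. Since $L$ is fixed,
we obtain, for large $J$,
$$
\mathbb E\,K^Z\le c^{-J}\la^{-o(J)}\le(2/c)^J.
$$
The constant $c$ does not depend on $K$, so we may take
$K\ge(4/c)^{1/\ep}$ at the outset. Markov's inequality then gives
$\Pr(Z>\ep J)\le2^{-J}$. This proves Lemma~\ref{lem:rare}, and with it
Theorems~\ref{thm:1} and~\ref{thm:2}.
\qed

\def\refname{Bibliography}
\begin{thebibliography}{99}

\bibitem{Ba} A. Baker, \emph{Transcendental Number Theory}, Cambridge
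University Press, 1975.

\bibitem{BC} T. F. Bloom and E. Croot, \emph{Integers with small digits in
multiple bases}, arXiv:2509.02835.

\bibitem{BY} S. A. Burrell and H. Yu, \emph{Digit expansions of numbers in
different bases}, J. Number Theory \textbf{226} (2021), 284--306.

\bibitem{CS} E. Corso and P. Shmerkin, \emph{Dynamical self-similarity,
$L^q$-dimensions and Furstenberg slicing in $\R^d$}, arXiv:2409.04608.

\bibitem{CMS} E. Croot, H. Mousavi and M. Schmidt, \emph{On a conjecture of
Graham on the $p$-divisibility of central binomial coefficients},
Mathematika \textbf{70} (2024); arXiv:2201.11274.

\bibitem{EGRS} P. Erd\H os, R. L. Graham, I. Z. Ruzsa and E. G. Straus,
\emph{On the prime factors of $\binom{2n}{n}$}, Math. Comp. \textbf{29}
(1975), 83--92.

\bibitem{GMR} D. Glasscock, J. Moreira and F. K. Richter, \emph{Additive and
geometric transversality of fractal sets in the integers}, J. London Math.
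Soc. \textbf{109} (2024).

\bibitem{HKY} B. R. Hunt, I. Kan and J. A. Yorke, \emph{When Cantor sets
intersect thickly}, Trans. Amer. Math. Soc. \textbf{339} (1993), 869--888.

\bibitem{JR} T. Jordan and A. Rapaport, \emph{Dimension of ergodic measures
projected onto self-similar sets with overlaps}, Proc. London Math. Soc.
\textbf{122} (2021), 191--206.

\bibitem{Ma} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean
Spaces}, Cambridge University Press, 1995.

\bibitem{Mc} C. McDiarmid, \emph{On the method of bounded differences}, in:
Surveys in Combinatorics 1989, Cambridge University Press, 148--188.

\bibitem{Ne} S. E. Newhouse, \emph{The abundance of wild hyperbolic sets and
non-smooth stable sets for diffeomorphisms}, Publ. Math. IH\'ES \textbf{50}
(1979), 101--151.

\bibitem{PS} Y. Peres and P. Shmerkin, \emph{Resonance between Cantor sets},
Ergodic Theory Dynam. Systems \textbf{29} (2009), 201--221.

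\bibitem{Po} C. Pomerance, \emph{Divisors of the middle binomial
coefficient}, Amer. Math. Monthly \textbf{122} (2015), 636--644.

\bibitem{Sh} P. Shmerkin, \emph{On Furstenberg's intersection conjecture,
self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math.
\textbf{189} (2019), 319--391.

\bibitem{Wu} M. Wu, \emph{A proof of Furstenberg's conjecture on the
intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math.
\textbf{189} (2019), 707--751.

\bibitem{Yu} H. Yu, \emph{Fractal projections with an application in number
theory}, arXiv:2004.05924.

\bibitem{Sl} \emph{Slices of Cantor dusts and projections in algebraic
directions}, preprint, arXiv:2612.30267.

\end{thebibliography}

\end{document}
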